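\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{defin}{\medskip\par\noindent\textbf{Definition.}}{\medskip}
\newenvironment{proof}{\par\noindent\textbf{Proof.}}{\hfill$\Box$\medskip}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Push}{\mathrm{Push}}
\newcommand{\intr}{\mathrm{int}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{\large\bfseries TRIANGULATIONS OF AN UNRECOGNISABLE 3-COMPLEX}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}\noindent\small\textsc{Abstract}.
The number of moves separating two triangulations of a closed orientable 3-manifold has a computable bound. We show that this fails in dimension three as soon as a surface of branching is allowed. Two handlebodies, glued by a two-sheeted covering between their boundaries, can form a simply connected polyhedron that no algorithm recognises. So the homeomorphism problem for finite simplicial complexes is unsolvable in dimension three. This is one dimension lower than in Markov's theorem, and it is the lowest possible. We also show that every computably enumerable equivalence relation reduces to homeomorphism of simply connected 3-complexes.
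\end{quotation}

\section{\normalsize INTRODUCTION}

A finite simplicial complex can be altered in small steps that leave its underlying space unchanged. A \textit{stellar move} either places a new vertex inside a simplex and subdivides by coning, or undoes such a subdivision. By a theorem of Alexander and Newman (see~\cite{lickorish}), two finite complexes are PL homeomorphic precisely when stellar moves take one of them to a complex isomorphic to the other. For manifolds, Pachner~\cite{pachner} showed that a finite list of moves in each dimension is enough.

Neither theorem says how many moves are needed. If, for the triangulations of a fixed space, this number is bounded by a computable function of the number of simplices, then the space can be recognised by trying all sequences of that length. Mijatovi\'c made this the basis of a programme for 3-manifolds. He found explicit bounds for the 3-sphere~\cite{mij1}, as did King~\cite{king}, and for a large class of Seifert fibred spaces~\cite{mij2}. Geometrisation has since solved the homeomorphism problem for closed orientable 3-manifolds~\cite{kuperberg}, so a computable bound exists for all of them (see~\cite{lackenby}).

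In every other dimension the answer is known for arbitrary complexes. The homeomorphism problem for 2-complexes is solvable, and is equivalent to graph isomorphism~\cite{oww}. From dimension four onwards it is unsolvable, by Markov's theorem on manifolds~\cite{markov} (see~\cite{fhk} for a recent account, and~\cite{nba} for the consequence for moves). As far as we know, the case of 3-complexes has remained open. One might expect a positive answer, since 3-complexes are assembled from 3-manifolds much as 2-complexes are assembled from surfaces. The answer is negative, even for very mild singularities.

\begin{thm}\label{thm:X}
There are orientable handlebodies $A$ and $B$, and a two-sheeted covering $\partial B\to\partial A$, such that the polyhedron $X$ obtained by gluing $B$ to $A$ along this covering is simply connected and has the following property. No algorithm decides whether a given finite 3-dimensional simplicial complex is homeomorphic to $X$.

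This remains true if the input is promised to be another gluing of $A$ and $B$ by a two-sheeted covering, which is either PL homeomorphic to $X$ or not simply connected.
\end{thm}

Away from a single closed surface, $X$ is a 3-manifold. Along that surface it looks like three half-spaces with a common boundary plane. The dimension in theorem~\ref{thm:X} cannot be lowered, by~\cite{oww}. Nor can the degree of the covering, because gluings of degree one are Heegaard splittings of closed orientable 3-manifolds.

\begin{cor}\label{cor:moves}
There is no computable function $f$ such that any two triangulations of $X$ with at most $t$ tetrahedra are related by at most $f(t)$ stellar moves. There is no computable bound on the size of the intermediate triangulations either.
\end{cor}

The proof uses only that the moves preserve the homeomorphism type and can be listed effectively. So it applies equally to Pachner moves in the two handlebodies, supplemented by any such moves along the singular surface.

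Our second theorem shows that the problem stays unsolvable when all inputs are simply connected, and measures how hard it is. An equivalence relation on the natural numbers is \textit{computably enumerable} if some algorithm lists all related pairs.

\begin{thm}\label{thm:universal}
For every computably enumerable equivalence relation $\sim$ there is an algorithm that constructs, from each natural number $i$, a finite simply connected 3-complex $Z(i)$, such that $Z(i)$ and $Z(j)$ are homeomorphic if and only if $i\sim j$.
\end{thm}

Isomorphism of finitely presented groups is such a relation, and so is PL homeomorphism of finite complexes of arbitrary dimension. Both classification problems are therefore contained in the classification of simply connected 3-complexes. Homeomorphic 3-complexes are PL homeomorphic~\cite{brown}, so homeomorphism of 3-complexes is itself computably enumerable. The decision problem is thus exactly as hard as the halting problem.

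The overall plan is Markov's: we turn a word into a space whose homeomorphism type depends only on the group element that the word represents. The group theory is that of Adian and Rabin, in a form due to Gordon~\cite{miller}, and theorem~\ref{thm:universal} is modelled on Miller's work on universal decision problems for groups~\cite{millerbook}. Our homeomorphisms are Birman's pushing maps~\cite{birman}. The idea of comparing two quotients of one free group comes from Mihailova~\cite{mihailova}, and separating crossing strands on the sheets of a branched cover is a familiar device. What is new is a way of combining them in dimension three, where there is no room for the handle slides in Markov's argument.

\section{\normalsize HANDLEBODIES AND PUSHING MAPS}\label{sec:prelim}

All surfaces are compact and oriented. A surface has the same mapping classes in the smooth, PL and topological categories, and a PL homeomorphism of the boundary of a handlebody that extends over it has a PL extension. We use smooth maps to describe mapping classes and PL representatives to glue. The normal closure of a set of elements is denoted by $\nc{\ \cdot\ }$.

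Let $S$ be a connected surface with non-empty boundary. Its \textit{double} is the closed surface $DS=\partial(S\times[0,1])$, with \textit{lower half} $S\times\{0\}$ and \textit{upper half} $S\times\{1\}$. The projection $DS\to S$ is the \textit{fold}. A path $\gamma$ in $S$ with both ends on $\partial S$ determines a loop $d(\gamma)$ in $DS$, namely the boundary of the singular rectangle $\gamma\times[0,1]$.

Let $\cC$ be a finite family of disjoint simple closed curves in the interior of $S$. Write $S/\cC$ for the surface obtained by cutting along $\cC$ and capping each new boundary circle with a disc. We call $\cC$ \textit{admissible} if every component of $S-\cC$ meets $\partial S$.

\begin{defin}
Let $\cC$ be admissible. Attach 2-handles to $S\times[0,1]$ along $\cC\times\{1\}$, to obtain a cobordism $V$ from $S$ to $S/\cC$. The manifold $H(S,\cC)$ is the union of a lower and an upper copy of $V$, glued by the identity of $S/\cC$.
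\end{defin}

We identify the boundary of $H(S,\cC)$ with $DS$ in the obvious way. Seen from the middle, $H(S,\cC)$ is $(S/\cC)\times[0,1]$ with 1-handles attached. It is connected and orientable, and $S/\cC$ has no closed component. So it is a handlebody.

\begin{lem}\label{lem:kernel}
The kernel of $\pi_1(DS)\to\pi_1(H(S,\cC))$ is normally generated by the copies of the curves of $\cC$ in both halves, together with the loops $d(\gamma)$, where $\gamma$ runs over the paths in $S-\cC$ with ends on $\partial S$.
\end{lem}

\begin{proof}
The curves of $\cC$ bound the core discs of the 2-handles, and $d(\gamma)$ bounds a singular rectangle lying over $\gamma$. For the converse, cut $H(S,\cC)$ along the core discs. This leaves $(S/\cC)\times[0,1]$. Choose disjoint properly embedded arcs that miss the caps and cut $S/\cC$ into discs. The rectangles over these arcs cut the rest into balls. So $H(S,\cC)$ is obtained from $DS$ by attaching 2-cells along loops from our list, and then 3-cells.
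\end{proof}

The case $\cC=\emptyset$ says that the loops $d(\gamma)$ normally generate the kernel of the map $\pi_1(DS)\to\pi_1(S)$ induced by the fold.

Let $f$ be a homeomorphism of $S$ that fixes $\partial S$ pointwise. We shall regard it as a homeomorphism of $DS$ by letting it \textit{act on the lower half only}. If $f$ is the identity near a family of curves $\cC$, it also induces a homeomorphism of $S/\cC$, which is the identity on the caps. All isotopies below fix the boundary pointwise.

\begin{lem}\label{lem:extend}
Let the admissible family $\cC$ be a disjoint union $\cC_1\cup\cC_2$, where $\cC_2$ may be empty. Suppose that
\begin{enumerate}
\item[(i)] $f$ is the identity near $\cC_1$;
\item[(ii)] the map it induces on $S/\cC_1$ is isotopic to a homeomorphism $f'$ that is the identity near $\cC_2$;
\item[(iii)] the map that $f'$ induces on $S/\cC$ is isotopic to the identity.
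\end{enumerate}
Then $f$ extends over $H(S,\cC)$.
\end{lem}

\begin{proof}
Build the lower copy of $V$ in five stages: a product over $S$, the 2-handles along $\cC_1$, a product over $S/\cC_1$, the 2-handles along $\cC_2$, and a product over $S/\cC$. On the first product use $f\times\mathrm{id}$. On the 2-handles use the identity. On the other two products use the isotopies in (ii) and (iii). The resulting homeomorphism is the identity on the last copy of $S/\cC$, so it extends by the identity over the upper copy of $V$.
\end{proof}

We now recall the pushing maps; see~\cite{birman} or~\cite[section~4.2.5]{fm}. Let $R$ be a surface and let $D$ be a disc in its interior, with centre $p$ and a chosen tangent direction at $p$. Take an isotopy of $R$ that starts at the identity and ends at a map fixing $D$ pointwise. The track of the chosen direction is a loop in the unit tangent bundle of $R$, which we call a \textit{framed loop}. The final map restricts to a homeomorphism of $R-\intr(D)$ that fixes the boundary. It is called the \textit{push of $D$} along the framed loop. We need the following standard facts.

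\begin{itemize}
\item Every framed loop arises in this way, from an isotopy supported near $D$ and the underlying loop in $R$.
\item Up to isotopy, the push depends only on the homotopy class of the framed loop.
\item Pushing is a homomorphism from the fundamental group of the unit tangent bundle to the mapping class group of $R-\intr(D)$. (We multiply loops from right to left.)
\end{itemize}

A nowhere zero vector field on $R$ frames every loop. In its presence we get a homomorphism $\Push$ defined on $\pi_1(R,p)$ itself.

\section{\normalsize THE MAIN THEOREM}

The results in the introduction all follow from one construction, which works for any finite presentation.

\begin{thm}\label{thm:main}
Let $\Gamma=\langle x_1,\dots,x_n\mid r_1,\dots,r_k\rangle$ be a finitely presented group. There are handlebodies $A$ and $B$, a closed connected surface $\Sigma$, a two-sheeted covering $\pi\colon\partial B\to\Sigma$, an embedded wedge $\Theta\subset\Sigma$ of $n$ oriented circles, and a homeomorphism $\varphi_w\colon\partial A\to\Sigma$ for each word $w$ in the generators, with the following properties. Let $X_w$ be the polyhedron obtained by attaching $A$ and $B$ to $\Sigma$ by $\varphi_w$ and $\pi$ respectively.
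\begin{enumerate}
\item[(a)] Sending $x_i$ to the $i$-th circle of $\Theta$ gives an isomorphism $\Gamma/\nc{w}\to\pi_1(X_w)$.
\item[(b)] If $w$ and $w'$ represent the same element of $\Gamma$, then there is a PL homeomorphism $X_w\to X_{w'}$ that is the identity on $\Theta$.
\item[(c)] There is an algorithm that constructs from $w$ a triangulation of $X_w$, in which $\Theta$ is a subcomplex. The number of tetrahedra is bounded by a linear function of the length of $w$.
\end{enumerate}
\end{thm}

The substance is in (b), and the idea is as follows. We draw the relators as immersed curves in a planar surface $Q$ whose fundamental group is free on the generators. The word $w$ is recorded by pushing a disc around $Q$. In a suitable branched double cover the relators become disjoint and embedded, so they can bound discs in a handlebody $B$. A push along a product of conjugates of relators then extends over $B$, provided that it takes the right route among the branch points. The handlebody $A$ is chosen so that this route makes no difference to it.

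Section~\ref{sec:cover} constructs the cover. Section~\ref{sec:spaces} defines the spaces $X_w$ and proves theorem~\ref{thm:main}. The group theory enters only in section~\ref{sec:conclusion}.

\section{\normalsize SEPARATING THE RELATORS}\label{sec:cover}

Let $Q\subset\RR^2$ be a disc with $n$ holes. Choose a small disc $D$ in its interior, with centre $p$. Identify $\pi_1(Q,p)$ with the free group $F$ on $x_1,\dots,x_n$, using a standard system of loops around the holes. Put $N=\nc{r_1,\dots,r_k}\subset F$, so that $\Gamma=F/N$. Loops in $Q$ will be framed by a constant vector field on $\RR^2$.

Choose oriented immersed closed curves $\rho_1,\dots,\rho_k$ in $\intr(Q)-D$, in general position, with $\rho_j$ freely homotopic in $Q$ to $r_j$. By adding small kinks we arrange that \textit{each $\rho_j$ has rotation number $+1$}. The components of the complement of these curves in $Q$ will be called \textit{regions}.

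Next we choose disjoint short arcs in $\intr(Q)-D$, called \textit{slits}, of two kinds.
\begin{itemize}
\item At each double point, select one of the two strands. Place two slits across it, one just before the double point and one just after. Each meets the curves in a single transverse point.
\item Place one further slit in the interior of each region.
\end{itemize}
Take two copies of $Q$, cut both along the slits, and reglue them crosswise. This gives a double cover of $Q$, branched at the ends of the slits. Every region contains a branch point.

The curve $\rho_j$ has a closed lift $\hat\rho_j$ that runs in the first sheet, except between the two slits at a double point where its strand was selected. There it runs in the second sheet. At each double point the two strands therefore lie in different sheets, so
$$\cR=\{\hat\rho_1,\dots,\hat\rho_k\}$$
is a family of disjoint simple closed curves. If a point of some $\rho_j$ is not a double point, then exactly one of its two preimages lies on $\cR$.

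Remove from $Q$ a small open disc around each branch point, disjoint from $D$ and from the curves. We call these the \textit{branch holes}. What is left is a surface $P$ with an unbranched double cover $\pi\colon\hat P\to P$. We give $\hat P$ the lifted orientation and the lifted vector field. The preimage of $D$ consists of two discs $D'$ and $D''$, and we write $p'$ for the centre of $D'$. Finally put
$$S=P-\intr(D),\qquad \hat S=\pi^{-1}(S)=\hat P-\intr(D'\cup D'').$$

The branch points allow any path to avoid $\cR$.

\begin{lem}\label{lem:lift}
Let $\gamma$ be a path in $P$ whose ends do not lie on the curves $\rho_j$, and choose any preimage of each end. These preimages are joined by a path $\hat\gamma$ in $\hat P-\cR$ whose projection is obtained from $\gamma$ by a homotopy and by inserting loops around branch holes. The same holds with $S$ and $\hat S$ in place of $P$ and $\hat P$.
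\end{lem}

\begin{proof}
Make $\gamma$ transverse to the curves and disjoint from their double points. Lift it, starting at the chosen point. At any moment when $\gamma$ is inside a region we may insert a detour that stays in this region, runs to a branch hole, goes once around it and returns the way it came. The detour can avoid $D$ if $\gamma$ does. It misses the curves, and it moves the lift to the other point of the fibre.

Just before each crossing with a curve, insert a detour if the lift would otherwise hit $\cR$. The lift then passes through the preimage that is not on $\cR$. After the last crossing, insert one more detour if this is needed to arrive at the chosen point.
\end{proof}

Two consequences will be used. The surfaces $\hat P-\cR$ and $\hat S-\cR$ are connected. Also, since loops around branch holes are trivial in $Q$, the homomorphism
\begin{equation}\label{eq:onto}
\pi_1(\hat P-\cR,\,p')\longrightarrow\pi_1(Q,p)=F
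\end{equation}
induced by the projection is onto.

\section{\normalsize THE POLYHEDRA $X_w$}\label{sec:spaces}

Let $\cB$ be the family in $S$ consisting of one curve parallel to the boundary of each branch hole. Let $c$ be a curve in $\hat S$ parallel and close to $\partial D''$, and let $\cC=\cR\cup\{c\}$. Both families are admissible. This is clear for $\cB$. For $\cC$, the connectedness of $\hat S-\cR$ shows that $\hat S-\cC$ has two components, one of them a collar of $\partial D''$, and both meet the boundary. Define
$$A=H(S,\cB),\qquad B=H(\hat S,\cC),\qquad \Sigma=DS.$$
Then $\partial A=\Sigma$, and the covering $\hat S\to S$ doubles to a two-sheeted covering $\pi\colon\partial B\to\Sigma$.

Let $\Theta$ be an embedded wedge of circles in the interior of the upper half of $\Sigma$ whose circles represent $x_1,\dots,x_n$ in $Q$. To obtain it, isotope a standard wedge in $Q$ off $D$ and off the branch holes. We use the track of its vertex to identify the two base points.

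Represent each $x_i$ by a fixed loop in $P$ based at $p$. A word $w$ then defines an element of $\pi_1(P,p)$, which we also call $w$. Let $\varphi_w=\Push(w)$. This is a homeomorphism of $S$, and so of $\Sigma$, acting on the lower half. For any homeomorphism $\varphi$ of $\Sigma$, let $X(\varphi)$ be the result of attaching $A$ to $\Sigma$ by $\varphi$ and $B$ to $\Sigma$ by $\pi$. Then $X_w=X(\varphi_w)$.

\subsection{\normalsize THE FUNDAMENTAL GROUP}

A handlebody is obtained from its boundary by attaching 2-cells and 3-cells. So $\pi_1(X_w)$ is the quotient of $\pi_1(\Sigma)$ by the images of the loops that lemma~\ref{lem:kernel} lists for $A$ and for $B$.

We may take the pushing isotopy to be supported away from $\cB$ and from the annuli that $\cB$ cuts off. Then $\varphi_w$ fixes the curves of $\cB$, and the loops to be killed are:
\begin{enumerate}
\item[(1)] the curves of $\cB$, in both halves;
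\item[(2)] the curves $\rho_j$, and the curve $\pi(c)$ parallel to $\partial D$, in both halves;
\item[(3)] the loops $d(\pi\hat\gamma)$, for paths $\hat\gamma$ in $\hat S-\cC$ with ends on $\partial\hat S$;
\item[(4)] the loops $\varphi_w(d(\gamma))$, for paths $\gamma$ in $S-\cB$ with ends on $\partial S$.
\end{enumerate}

\begin{lem}\label{lem:gamma}
Let $\Lambda$ be the quotient of $\pi_1(\Sigma)$ by the loops of types \textup{(1)}, \textup{(2)} and \textup{(3)}. The fold $\Sigma\to S\subset Q$ induces an isomorphism $\Lambda\to\Gamma$.
\end{lem}

\begin{proof}
Let $\gamma$ be any path in $S$ with ends on $\partial S$. Choose preimages of its ends that are not on $\partial D''$, and apply lemma~\ref{lem:lift}. The resulting path $\hat\gamma$ in $\hat S-\cR$ can be pushed off the collar of $\partial D''$, so we may assume that it lies in $\hat S-\cC$. The paths $\gamma$ and $\pi\hat\gamma$ differ by loops around branch holes, and by (1) such loops are trivial in $\Lambda$, in both halves. Hence $d(\gamma)$ is trivial in $\Lambda$ by (3).

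So the whole kernel of $\pi_1(\Sigma)\to\pi_1(S)$ dies in $\Lambda$. The loops of type (3) lie in that kernel. Therefore $\Lambda$ is the quotient of $\pi_1(S)$ by $\cB$, $\partial D$ and the $\rho_j$. Killing $\cB$ and $\partial D$ gives $\pi_1(Q)=F$, and killing the $\rho_j$ then gives $\Gamma$.
\end{proof}

It remains to find the images in $\Gamma$ of the loops of type (4). The fold takes $\varphi_w(d(\gamma))$ to the loop formed by the two paths $\varphi_w(\gamma)$ and $\gamma$. If $\gamma$ lies in an annulus cut off by $\cB$, these paths coincide.

Otherwise each end of $\gamma$ lies on $\partial Q$ or on $\partial D$. The pushing isotopy, extended by the identity over the branch holes, is an isotopy of $Q$. It fixes $\partial Q$ and moves every point of $D$ around a loop freely homotopic to $w$. Applying it to $\gamma$ shows that our loop is a product of conjugates of $w^{\pm1}$, one for each end of $\gamma$ that lies on $\partial D$. A path from $\partial Q$ to $\partial D$ gives exactly one such conjugate. So the loops of type (4) normally generate $\nc{w}$ in $\Gamma$. This proves (a) of theorem~\ref{thm:main}.

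\subsection{\normalsize THE HOMEOMORPHISMS}

We first describe two families of pushes, one for each handlebody.

\begin{lem}\label{lem:A}
If $\nu\in\pi_1(P,p)$ has trivial image in $F$, then $\Push(\nu)$ extends over $A$.
\end{lem}

\begin{proof}
We may assume that the push is the identity on $\cB$ and near the annuli that it cuts off. The surface $S/\cB$ consists of a copy of $Q-\intr(D)$ and some discs. The induced map is the identity on the discs, and on $Q-\intr(D)$ it is the push along $\nu$. The vector field is defined on all of $Q$, and $\nu$ is null-homotopic there. So the framed loop is null-homotopic, and the induced map is isotopic to the identity. Apply lemma~\ref{lem:extend} with $\cC_1=\cB$ and $\cC_2=\emptyset$.
\end{proof}

\begin{prop}\label{prop:B}
Every element of $N$ is the image of some $\xi\in\pi_1(P,p)$ with the following property: the homeomorphism $\Push(\xi)$ of $\Sigma$ is covered by a homeomorphism of $\partial B$ that extends over $B$.
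\end{prop}

\begin{proof}
Let $\lambda_j$ be a loop in $\hat P-\cR$ that runs from $p'$ to a point just to the right of $\hat\rho_j$, follows $\hat\rho_j$ once around on that side, and returns the way it came. Its image in $F$ is conjugate to $r_j$. Since the homomorphism~(\ref{eq:onto}) is onto, it maps the normal closure of $\lambda_1,\dots,\lambda_k$ onto $N$. Choose a loop $\hat\xi$ in this normal closure that maps to the given element, and let $\xi=\pi\hat\xi$.

Let $f_t$ be an isotopy of $P$ that pushes $D$ along $\xi$, chosen so that $f_1$ is the identity on a neighbourhood of $D$ containing $\pi(c)$. Lift it to an isotopy $\hat f_t$ of $\hat P$ that starts at the identity. This lift fixes $\partial\hat P$, and it carries $D'$ along the framed loop $\hat\xi$. Because $\hat\xi$ is closed, $\hat f_1$ is the identity near $D'$, and hence near $D''$ too. So $\hat f_1$ restricts to a homeomorphism $\hat f$ of $\hat S$ that fixes $\partial\hat S$ and covers $\Push(\xi)$. The same is then true of the corresponding maps of the doubles.

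We check the conditions of lemma~\ref{lem:extend} for $\hat f$, with $\cC_1=\{c\}$ and $\cC_2=\cR$. Condition (i) holds by the choice of $f_1$.

The surface $\hat S/\{c\}$ consists of a disc, on which the induced map is the identity, and a copy of $\hat P-\intr(D')$, on which it is $\hat f_1$. In this copy $D''$ has been filled in, so the route that $D''$ took no longer matters. The isotopy $\hat f_t$ exhibits the induced map as a push of $D'$ along $\hat\xi$. Since $\hat\xi$ misses $\cR$, this map is isotopic to a push $f'$ along $\hat\xi$ that is supported away from $\cR$. This is condition (ii).

The map that $f'$ induces on $\hat S/\cC$ is the push of $D'$ along the framed loop $\hat\xi$, now regarded as a framed loop in $\hat P/\cR$. Consider the cap of $\hat P/\cR$ that is attached to the part of the surface on the right of $\hat\rho_j$. This cap lies to the left of the curve, so its oriented boundary is $\hat\rho_j$. The tangent to $\hat\rho_j$ makes one positive turn relative to the vector field, because $\rho_j$ has rotation number $+1$. This is exactly the condition for the field to extend over the cap without zeros.

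Extend the field over these $k$ caps. Each $\lambda_j$ is null-homotopic in the union of the cut surface and these caps, and hence so is $\hat\xi$. The field is defined on this union, so $\hat\xi$ is null-homotopic as a framed loop. The push is therefore isotopic to the identity, which is condition (iii).
\end{proof}

Now let $g$ and $h$ be homeomorphisms of $\Sigma$. Suppose that $h$ extends to a homeomorphism $\bar h$ of $A$, and that $g$ is covered by the restriction of a homeomorphism $\bar g$ of $B$. For any $\varphi$, the three maps $\bar h^{-1}$ on $A$, $g$ on $\Sigma$ and $\bar g$ on $B$ fit together to give a homeomorphism
\begin{equation}\label{eq:coset}
X(\varphi)\longrightarrow X(g\,\varphi\,h).
\end{equation}
Indeed, a point $a\in\partial A$ is glued to $\varphi(a)$, and its image $h^{-1}(a)$ is glued to $g\varphi(a)$. A point $b\in\partial B$ is glued to $\pi(b)$, and its image $\bar g(b)$ is glued to $g\pi(b)$. A homeomorphism isotopic to the identity extends over $A$, so~(\ref{eq:coset}) also lets us change the attaching map by an isotopy.

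Suppose that $w$ and $w'$ represent the same element of $\Gamma$. Then the image of $w'w^{-1}$ in $F$ lies in $N$. Let $\xi$ be the element that proposition~\ref{prop:B} provides for it, and put
$$\nu=w^{-1}\xi^{-1}w'\in\pi_1(P,p).$$
The image of $\nu$ in $F$ is trivial, and $w'=\xi\,w\,\nu$. So $\varphi_{w'}$ is isotopic to
$$\Push(\xi)\ \varphi_w\ \Push(\nu).$$
By proposition~\ref{prop:B} and lemma~\ref{lem:A} we may take $g=\Push(\xi)$ and $h=\Push(\nu)$ in~(\ref{eq:coset}). With PL representatives this gives a PL homeomorphism $X_w\to X_{w'}$. On $\Sigma$ it equals $g$, which is the identity on the upper half and so on $\Theta$. This proves (b).

\subsection{\normalsize THE TRIANGULATIONS}

Fix a triangulation $\tau$ of $\Sigma$ that contains $\Theta$ as a subcomplex. Extend $\tau$ over $A$, and extend its lift $\pi^{-1}(\tau)$ over $B$. For each of the $2n$ letters $y=x_i^{\pm1}$, fix a PL representative of $\varphi_y$. Fix also a triangulation of $\Sigma\times[0,1]$ that restricts to $\tau$ on $\Sigma\times\{0\}$ and to $\varphi_y^{-1}(\tau)$ on $\Sigma\times\{1\}$, and call it the \textit{layer} of $y$. The map $\varphi_y$ takes the top of this layer simplicially to $(\Sigma,\tau)$. All this is a finite amount of data, independent of $w$.

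Given $w=y_1\cdots y_\ell$, stack the layers of $y_\ell,\dots,y_1$ on $\partial A$ in this order, gluing the top of each to the next copy of $(\Sigma,\tau)$ by the corresponding $\varphi_y$. Attach $B$ to the last copy by $\pi$. The layers only add a collar to $A$, and the total attaching map is $\varphi_{y_1}\cdots\varphi_{y_\ell}$, which represents $\varphi_w$. So we have decomposed $X_w$ into a number of tetrahedra that is linear in $\ell$. The second barycentric subdivision is a simplicial complex. This proves (c), and with it theorem~\ref{thm:main}.

\section{\normalsize CONCLUSION OF THE PROOFS}\label{sec:conclusion}

We use the following form of the Adian--Rabin construction. It is due to Gordon and is proved in~\cite[lemma~3.6]{miller}.

\begin{lem}\label{lem:rabin}
Let $G$ be a group given by a finite presentation with generators $g_1,\dots,g_m$, and let $u$ be a word in these generators. Let $L_u$ be obtained by adding generators $\alpha,\beta,\delta$ and the relations
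\begin{align*}
\alpha^{-1}\beta\alpha&=\delta^{-1}\beta^{-1}\delta\beta\delta,\\
\alpha^{-2}\beta^{-1}\alpha\beta\alpha^{2}&=\delta^{-2}\beta^{-1}\delta\beta\delta^{2},\\
\alpha^{-3}[u,\beta]\alpha^{3}&=\delta^{-3}\beta\delta^{3},\\
\alpha^{-(3+i)}g_i\beta\alpha^{3+i}&=\delta^{-(3+i)}\beta\delta^{3+i}\qquad(1\le i\le m).
\end{align*}
If $u=1$ in $G$, then $L_u$ is trivial. If $u\neq1$ in $G$, then $G$ embeds in $L_u$.
\end{lem}

\noindent\textbf{Proof of theorem~\ref{thm:X}.}
By the Novikov--Boone theorem (see~\cite{miller}) there is a finitely presented group $G$ with unsolvable word problem. Form the presentation in lemma~\ref{lem:rabin}, but with a new generator $s$ written in place of $u$. This defines a single finitely presented group $\Gamma$, and for every word $u$ in the generators of $G$ we have
$$\Gamma/\nc{s^{-1}u}\cong L_u.$$
Apply theorem~\ref{thm:main} to $\Gamma$ and set $X=X_{s^{-1}}$. By (a) its fundamental group is $L_1$, which is trivial. Let $T_u$ be the triangulation of $X_{s^{-1}u}$ given by (c). All these spaces are gluings of the same two handlebodies by two-sheeted coverings.

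If $u=1$ in $G$, then $s^{-1}u=s^{-1}$ in $\Gamma$, because the relations of $G$ hold in $\Gamma$. By (b), $T_u$ is PL homeomorphic to $X$. If $u\neq1$ in $G$, then by (a) the group $\pi_1(T_u)\cong L_u$ contains $G$, so $T_u$ is not simply connected. An algorithm that told these two cases apart would solve the word problem in $G$.
\hfill$\Box$\medskip

\noindent\textbf{Proof of corollary~\ref{cor:moves}.}
Suppose that either bound were computable. Given $u$, construct $T_u$ and evaluate the bound for the pair $T_u$, $T_1$. Up to isomorphism only finitely many complexes can be reached from $T_u$ within that bound, and they can all be listed. If $u=1$ in $G$, then $T_1$ is on the list. If $u\neq1$ it is not, since the moves preserve the homeomorphism type. This again solves the word problem.
\hfill$\Box$\medskip

For theorem~\ref{thm:universal} we mark the generators, so that the homeomorphism type records the group element exactly.

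\begin{prop}\label{prop:exact}
Let $G$ be a finitely presented group. There is an algorithm that constructs, from each word $u$ in its generators, a finite simply connected 3-complex $Z_u$. The complexes $Z_u$ and $Z_v$ are homeomorphic if and only if $u=v$ in $G$.
\end{prop}

\begin{proof}
We may assume that $G$ has at least one generator. Apply theorem~\ref{thm:main} to $\Gamma=G*\langle s\rangle$. The fundamental group of $X_{s^{-1}u}$ is $G$, with $s$ equal to $u$.

Obtain $Z_u$ from $X_{s^{-1}u}$ as follows. Attach a 2-disc along each circle of $\Theta$. On the $i$-th circle choose two points other than the vertex, in the order given by the orientation. Attach $2i-1$ intervals at the first point and $2i$ intervals at the second, each by one of its ends. The circles of $\Theta$ generate $\pi_1(X_{s^{-1}u})$, so $Z_u$ is simply connected.

If $u=v$ in $G$, then (b) gives a homeomorphism $X_{s^{-1}u}\to X_{s^{-1}v}$ that is the identity on $\Theta$. It extends to a homeomorphism $Z_u\to Z_v$.

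Conversely, a homeomorphism $Z_u\to Z_v$ preserves local dimension. So it takes $X_{s^{-1}u}$ to $X_{s^{-1}v}$, the union of the discs to the union of the discs, and the intervals to the intervals. It therefore preserves $\Theta$ and fixes its vertex. Counting intervals shows that it fixes each chosen point, so it takes each circle to itself and preserves its orientation. By (a), the identity map on generators defines an isomorphism
$$\Gamma/\nc{s^{-1}u}\longrightarrow\Gamma/\nc{s^{-1}v}.$$
Thus $u=s=v$ in the second group, which is $G$.
\end{proof}

\noindent\textbf{Proof of theorem~\ref{thm:universal}.}
Consider the group with generators $e_0,e_1,e_2,\dots$ and relations $e_i=e_j$ for all $i\sim j$. It is free on the equivalence classes, so $e_i=e_j$ holds in it exactly when $i\sim j$. The Higman--Neumann--Neumann construction~\cite[theorem~IV.3.1]{ls} embeds it in a two-generator group with a computably enumerable set of relations, and sends $e_i$ to a word that can be computed from $i$. By Higman's theorem~\cite[theorem~IV.7.1]{ls}, any such group embeds in a finitely presented group $G$. So there are words $u_i$, computable from $i$, with $u_i=u_j$ in $G$ if and only if $i\sim j$. Put $Z(i)=Z_{u_i}$ and apply proposition~\ref{prop:exact}.
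\hfill$\Box$\medskip

The construction depends on the fact that two of the three sheets along $\Sigma$ are exchanged by going around suitable loops. We do not know whether the homeomorphism problem is solvable for three handlebodies attached to a common surface by homeomorphisms, as in the spine of a trisected 4-manifold.

\end{document}
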